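\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RT}{\R\times\T}
\newcommand{\rt}{\R\times\T_\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title[Cubic NLS on $\R\times\T$ with large $L^2$ data]{Large data global well-posedness in $L^2$ for the cubic NLS on the waveguide $\R\times\T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing equation
\[
i\partial_tu+\Delta_{\RT}u=|u|^2u
\]
is globally well-posed in $H^s(\RT)$ for every $s\ge0$, with no restriction on the size of the data. This range includes the critical space $L^2$ and is optimal. It improves the range $s>\frac12$ of Chen--Song--Yang--Zhang--Zheng [arXiv:2411.10012] and removes the smallness assumption of Takaoka--Tzvetkov [J. Funct. Anal. 182 (2001), 427--442]. The focusing equation is globally well-posed below the mass of the Euclidean ground state, and this threshold is sharp. The main ingredient is a refined Strichartz estimate on short time intervals, which allows us to transfer Dodson's theorems from $\R^2$. In the defocusing case we also show that the $H^s$ norm grows at most like $T^{\frac{1-s}2+}$ for all $0<s<1$.
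\end{abstract}
\maketitle

\section{Introduction}
We study the Cauchy problem for the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=F(u):=\pm|u|^2u,\qquad t\in\R,\quad z=(x,y)\in\RT,\\
u(0)=u_0\in H^s(\RT),
\end{cases}
\end{equation}
where $\T=\R/2\pi\Z$. The sign $+$ is defocusing and the sign $-$ is focusing. Smooth solutions conserve
\[
\text{Mass: }M(u)=\int_{\RT}|u|^2\,dz,\qquad
\text{Energy: }E(u)=\int_{\RT}\Big(\frac12|\nabla u|^2\pm\frac14|u|^4\Big)dz.
\]
The scaling $u\mapsto\lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}z)$ preserves the mass and produces a solution on $\rt$, where $\T_\lambda=\R/2\pi\lambda\Z$. In this sense $L^2$ is the critical space.

On $\R^2$, global solutions with large data below the energy space were first constructed by Bourgain \cite{Bour98}. The $I$-method of Colliander--Keel--Staffilani--Takaoka--Tao reached $s>\frac47$ in \cite{CKSTT02} and $s>\frac12$ in \cite{CKSTT08}. Dodson \cite{Dod-def,Dod-foc} settled the problem in $L^2(\R^2)$, for all data in the defocusing case and for $M(u_0)<\|Q\|_{L^2(\R^2)}^2$ in the focusing case. Here $Q$ is the ground state, the positive radial decaying solution of $\Delta Q-Q+Q^3=0$ on $\R^2$. A different proof of the defocusing theorem was recently given by Wang \cite{Wang}. On $\T^2$, Herr--Kwak \cite{HK1,HK2} proved the corresponding global results for $s>0$. They also showed that the flow is not locally uniformly continuous on $L^2(\T^2)$.

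On $\RT$, Takaoka--Tzvetkov \cite{TT} proved the $L^4$ Strichartz estimate with no loss of derivatives. They deduced local well-posedness in $L^2$, and global well-posedness for small mass. For large data in the defocusing case, Deng--Fan--Yang--Zhao--Zheng \cite{DFYZZ} obtained global well-posedness for $s>\frac35$. Chen--Song--Yang--Zhang--Zheng \cite{CSYZZ} lowered this to $s>\frac12$ and proved
\begin{equation}\label{old}
\|u(T)\|_{H^s}\lesssim T^{\frac{s(1-s)}{4s-2}+},\qquad \tfrac12<s<1.
\end{equation}
To our knowledge these are the best large data results so far. Our main theorem covers the whole range.

\begin{theorem}\label{thm1}
Let $s\ge0$. For every $u_0\in H^s(\RT)$, the defocusing equation \eqref{NLS} has a unique global solution $u\in C(\R;H^s)\cap L^4_{\rm loc}(\R;L^4)$, and
\begin{equation}\label{L4}
\sup_{t_0\in\R}\|u\|_{L^4([t_0,t_0+1]\times\RT)}\le C(M_0)\qquad\text{whenever }M(u_0)\le M_0.
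\end{equation}
For each $T$, the map $u_0\mapsto u\in C([-T,T];H^s)$ is Lipschitz on bounded subsets of $H^s$. If $0<s<1$, then for every $\eps>0$
\begin{equation}\label{growth}
\|u(T)\|_{H^s(\RT)}\le C(s,\eps,\|u_0\|_{H^s})\,T^{\frac{1-s}2+\eps},\qquad T\ge1.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Let $M_0<\|Q\|_{L^2(\R^2)}^2$. The conclusions of Theorem \ref{thm1} that precede \eqref{growth} hold for the focusing equation and data with $M(u_0)\le M_0$. There is a focusing solution of mass $\|Q\|_{L^2(\R^2)}^2$ which blows up in finite time.
\end{theorem}

\begin{remark}
The range $s\ge0$ is optimal. Solutions independent of $y$ solve the cubic NLS on $\R$, whose solution map is not uniformly continuous on bounded subsets of $H^s(\R)$ for $s<0$ \cite{CCT}. The exponent in \eqref{growth} is strictly smaller than the one in \eqref{old} for every $s\in(\frac12,1)$. We do not claim that it is sharp, and we do not know whether the $H^s$ norm stays bounded.
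\end{remark}

We now outline the proofs. Global well-posedness follows from \eqref{L4}, which we prove by induction on the mass. The key is to show that, on a short time interval, a free wave can have a large $L^4$ norm only by concentrating as it would on $\R^2$. A \emph{dyadic square} is a set $q=N(j+[0,1)^2)$ with $N\in2^\Z$ and $j\in\Z^2$. We write $\ell(q)=N$, and $P_q$ denotes the sharp Fourier projection to $q$.

\begin{theorem}[Refined Strichartz estimate]\label{refined}
Let $0<\delta\le\frac1{16}$ be dyadic, $0<T\le\delta^4$ and $\|f\|_{L^2(\RT)}\le1$. Then
\[
\|e^{it\Delta}f\|_{L^4([0,T]\times\RT)}^4\le C\delta+C_\delta\,(T+\mathcal A)^{\frac1{16}},
\]
where $C$ is an absolute constant and
\[
\mathcal A=\sup\big\{\ell(q)^{-1}|e^{it\Delta}P_qf(z)|:\ \ell(q)\ge\delta^2T^{-1/2},\ |t|\le T^{1/2},\ z\in\RT\big\}.
\]
\end{theorem}

Euclidean estimates of this type go back to Bourgain \cite{Bour98}, Moyua--Vargas--Vega \cite{MVV} and B\'egout--Vargas \cite{BV}. As in \cite{BV}, we use a Whitney decomposition and Tao's bilinear restriction theorem \cite{Tao}. The closest result is the inverse theorem of Herr--Kwak \cite{HK2} on $\T^2$. There the time interval shrinks with the size of the Fourier support, and the proof uses additive combinatorics.

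To reach $L^2$ we need $T$ to be independent of the frequency, so a wave may wind around $\T$ arbitrarily many times. We overcome this as follows. Pairs of frequencies whose difference is nearly vertical contribute little, by an angular bilinear estimate in the spirit of \cite{CKSTT08,Takaoka,CSYZZ}. All other pairs have different velocities in the $\R$-direction. The corresponding wave packets meet only for about the time needed to go around $\T$ once, and on that time scale the Euclidean theory applies.

Given Theorem \ref{refined}, we remove one Euclidean bubble from the data. Dodson's theorems control the bubble, and the induction hypothesis controls the rest. Induction of this kind is due to Bourgain \cite{Bour99}, and the transfer of Euclidean theorems to periodic domains to Ionescu--Pausader \cite{IP}. The idea of identifying weak limits of rescaled nonlinear solutions through their scattering data comes from Kwak \cite{Kwak}; see also \cite{HK2}.

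For \eqref{growth} we use the $I$-method with the resonant decomposition of \cite{CKSTT08}, which was adapted to $\RT$ in \cite{Takaoka,CSYZZ}. Let $0<s<1$, let $N$ be a large dyadic number, and let $K\sim N^{1-s}$ be dyadic. Let $I$ be the Fourier multiplier with symbol $m(|\xi|)$, where $m(r)=m_0(r/N)$ is smooth and nonincreasing,
\[
m(r)=1\quad(r\le N),\qquad m(r)=(N/r)^{1-s}\quad(r\ge2N),
\]
and $w(r):=rm(r)$ is increasing. Put
\[
E_N(u)=\|\nabla Iu\|_{L^2}^2+\tfrac12\|1_{|D|\le N}u\|_{L^4}^4 .
\]
In Section \ref{Imethod} we construct a modified energy $\mathcal E$ with the following properties.

\begin{proposition}[Fixed-time bound]\label{prop-fixed}
Suppose that
\begin{equation}\label{hyp}
\|u\|_{L^2}\le A,\qquad\|\nabla Iu\|_{L^2}\le AK.
\end{equation}
Then $|\mathcal E(u)-E_N(u)|\lesssim_{A,s}K^2N^{-s/2}$.
\end{proposition}

\begin{proposition}[Energy increment]\label{prop-incr}
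Let $u$ be an $H^\infty$ solution of the defocusing equation such that $u(t_0)$ satisfies \eqref{hyp}. Then for every $\eps>0$
\[
|\mathcal E(u(t_0+1))-\mathcal E(u(t_0))|\lesssim_{A,s,\eps}K^2N^{-2s+\eps}.
\]
\end{proposition}

The gain over \eqref{old} comes from \eqref{L4}. It lets us use time steps of length one, whereas the local theory at the level of $H^1$ gives steps of length $K^{-2}$.

Section \ref{Pre} contains the linear estimates and the local theory. In Section \ref{Induction} we deduce global well-posedness from Theorem \ref{refined} and prove Theorem \ref{thm2}. In Section \ref{Imethod} we define $\mathcal E$, prove Proposition \ref{prop-fixed}, and derive \eqref{growth} from Proposition \ref{prop-incr}. Proposition \ref{prop-incr} is proved in Section \ref{Multi}, and Theorem \ref{refined} in Section \ref{Refined}.

\subsection{Notations}
We write $X\lesssim Y$ for $X\le CY$, with subscripts indicating parameters on which $C$ may depend. The symbols $\sim$ and $\ll$ have their usual meaning, and $\jp{x}=(1+|x|^2)^{1/2}$. Frequencies are written $\xi=(\mu,\eta)$. A \emph{row} is a set $\R\times\{\eta\}$ with $\eta\in\Z$. For a time interval $J$, $L^p(J)$ is the space-time Lebesgue space over $J$, and $S(J)=C(J;L^2)\cap L^4(J)$.

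\section{Preliminaries}\label{Pre}
\subsection{Linear estimates on the waveguide}
Let $\lambda\ge1$. On $\rt$ we set $\hat f(\xi)=\int f(z)e^{-iz\cdot\xi}dz$, and integration in $\xi$ means $\lambda^{-1}\sum_{\eta\in\lambda^{-1}\Z}\int d\mu$. For $L\in2^\Z$, let $P_{\le L}$ have symbol $\varphi(\xi/L)$, where $\varphi$ is a smooth bump function that equals $1$ for $|\xi|\le\frac12$ and vanishes for $|\xi|\ge1$. Let $P_{>L}=1-P_{\le L}$. These operators are uniformly bounded on every $L^p$. We also fix a Schwartz function $\psi$ on $\R$ with $|\psi|\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat\psi\subset[-1,1]$.

The estimate of Takaoka--Tzvetkov \cite{TT} reads $\|e^{it\Delta}f\|_{L^4([0,1]\times\RT)}\lesssim\|f\|_{L^2}$. By scaling, duality and the Christ--Kiselev lemma \cite{CK}, it gives on $\rt$, uniformly in $\lambda$,
\begin{equation}\label{Str}
\|v\|_{S(J)}\lesssim\|v(t_0)\|_{L^2}+\|(i\partial_t+\Delta)v\|_{L^{4/3}(J)},\qquad t_0\in J,\quad|J|\le\lambda^2.
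\end{equation}

\begin{lemma}[Local smoothing]\label{smoothing}
Let $R,L\ge1$ and $\lambda\ge2R$. Then on $\rt$
\[
\|P_{>L}v\|_{L^2([-R,R]^3)}\lesssim_R(L^{-1}+\lambda^{-1})^{\frac12}\big(\|v(0)\|_{L^2}+\|(i\partial_t+\Delta)v\|_{L^{4/3}([-R,R])}\big).
\]
\end{lemma}
\begin{proof}
Since $\frac43<2$, \eqref{Str} and the Christ--Kiselev lemma reduce the claim to free waves. For these it suffices to treat $|t|\le1$. Split the Fourier support into a part where $|\eta|\ge L/4$ and a part where $|\mu|\ge L/4$. For every $\tau$,
\[
\lambda^{-1}\#\{\eta\in\lambda^{-1}\Z:|\eta|\ge L/4,\ |\eta^2-\tau|\le1\}\lesssim L^{-1}+\lambda^{-1}.
\]
Hence Plancherel's theorem in $t$ and Cauchy--Schwarz give, for each $y$,
\[
\int\Big|\psi(t)\lambda^{-1}\sum_{|\eta|\ge L/4}c_\eta e^{iy\eta-it\eta^2}\Big|^2dt\lesssim(L^{-1}+\lambda^{-1})\,\lambda^{-1}\sum_\eta|c_\eta|^2 .
\]
With Plancherel's theorem in $x$, this bounds the first part in $L^\infty_yL^2_{t,x}$. The second part is bounded in $L^\infty_xL^2_{t,y}$ in the same way, with an integral in place of the sum.
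\end{proof}

\subsection{The local theory}
A \emph{solution} on a compact interval $J$ is a function in $S(J)$ that satisfies Duhamel's formula. The next lemma is standard. As on $\R^2$, its proof uses only \eqref{Str} and the inequality $|F(u)-F(v)|\lesssim(|u|^2+|v|^2)|u-v|$; see \cite[Section 3]{KV}.

\begin{lemma}\label{local}
The following hold on $\rt$ for $t_0\in J$ and $|J|\le\lambda^2$, with constants independent of $\lambda$.
\begin{enumerate}
\item Each $L^2$ datum has a unique maximal solution. It conserves mass, and its $L^4$ norm diverges at any finite endpoint of its lifespan.
\item There is $\eps_0>0$ such that $\|e^{i(t-t_0)\Delta}u(t_0)\|_{L^4(J)}\le\eps_0$ implies that $u$ exists on $J$ and $\|u\|_{L^4(J)}\le2\eps_0$.
\item For each $A$ there is $\eps_1(A)>0$ with the following property. If $u$ is a solution on $J$, $\tilde u\in S(J)$, $\|\tilde u\|_{L^4(J)}\le A$ and
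\[
\|u(t_0)-\tilde u(t_0)\|_{L^2}+\|(i\partial_t+\Delta)\tilde u-F(\tilde u)\|_{L^{4/3}(J)}\le\eps_1(A),
\]
then $\|u\|_{L^4(J)}\le A+1$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Persistence of regularity]\label{persist}
Let $u$ be a solution on $J\times\RT$ with $|J|\le1$, $t_0\in J$ and $\|u\|_{L^4(J)}\le A$. Let $\omega:2^\Z\to(0,\infty)$ satisfy $\omega(8L)\le C_0\omega(L)$ and $\sum_{L\le1}\omega(L)<\infty$. Then
\[
\sum_L\omega(L)^2\big(\|P_{>L}u\|_{S(J)}^2+\|P_{>L}F(u)\|_{L^{4/3}(J)}^2\big)\lesssim_{A,C_0}\sum_L\omega(L)^2\|P_{>L}u(t_0)\|_{L^2}^2 .
\]
For $s\ge0$, such solutions with data in a bounded subset of $H^s$ belong to $C(J;H^s)$ and are Lipschitz functions of their data.
\end{lemma}
\begin{proof}
After subdividing $J$, we may assume that $\|u\|_{L^4(J)}\le\kappa$ with $\kappa$ small. Since $P_{>L}F(P_{\le L/8}u)=0$, we have $\|P_{>L}F(u)\|_{L^{4/3}}\lesssim\kappa^2\|P_{>L/8}u\|_{L^4}$. Thus the bounded sequence $x_L=\|P_{>L}u\|_{S(J)}$ satisfies
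\[
x_L\lesssim\|P_{>L}u(t_0)\|_{L^2}+\kappa^2x_{L/8}.
\]
Multiply by $\omega(L)$, take the $\ell^2$ norm over $L\le L_0$, absorb the last term, and let $L_0\to\infty$. This proves the estimate. For $\omega(L)=L^s$ with $s>0$, its right side is comparable to $\|u(t_0)\|_{\dot H^s}^2$.

If $v$ is a second solution with $\|v\|_{L^4(J)}\le\kappa$, then $\|u-v\|_{S(J)}\lesssim\|u(t_0)-v(t_0)\|_{L^2}$ by \eqref{Str}. Moreover
\[
\|P_{>L}(F(u)-F(v))\|_{L^{4/3}}\lesssim\kappa^2\|P_{>L/8}(u-v)\|_{L^4}+\kappa\|u-v\|_{L^4}\big(\|P_{>L/8}u\|_{L^4}+\|P_{>L/8}v\|_{L^4}\big).
\]
The same summation gives the Lipschitz bound in $H^s$.
\end{proof}

\subsection{Euclidean results and periodization}
Let $M_{\rm thr}=\infty$ in the defocusing case and $M_{\rm thr}=\|Q\|_{L^2(\R^2)}^2$ in the focusing case.

\begin{theorem}[Dodson \cite{Dod-def,Dod-foc}]\label{Dodson}
Every solution of the cubic NLS on $\R^2$ with $L^2$ data of mass less than $M_{\rm thr}$ is global and belongs to $L^4(\R\times\R^2)$.
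\end{theorem}

\begin{theorem}[Tao \cite{Tao}]\label{TaoThm}
Let $\frac53<p\le2$. Suppose that $g,g'\in L^2(\R^2)$ have Fourier supports in $\{|\xi|\le AN\}$, at distance at least $N/2$ from each other. Then
\[
\|e^{it\Delta}g\,e^{it\Delta}g'\|_{L^p(\R\times\R^2)}\lesssim_{A,p}N^{2-4/p}\|g\|_{L^2}\|g'\|_{L^2}.
\]
\end{theorem}

For $g\in\mathcal S(\R^2)$ let $\Pi_\lambda g(x,y)=\sum_{k\in\Z}g(x,y+2\pi\lambda k)$. The Fourier transform of $\Pi_\lambda g$ is the restriction of $\hat g$ to $\R\times\lambda^{-1}\Z$, so $\Pi_\lambda$ commutes with $e^{it\Delta}$.

\begin{lemma}\label{period}
For $g\in\mathcal S(\R^2)$,
\begin{equation}\label{kernel}
|e^{it\Delta}\Pi_\lambda g(x,y)|\lesssim_g\big(\jp t^{-1}+\lambda^{-1}\big)\jp{x/\jp t}^{-2}.
\end{equation}
Moreover, let $\lambda_n,\tau_n\to\infty$ with $\tau_n/\lambda_n^2\to0$, and let $D_n=[-\tau_n,\tau_n]\times\R\times[-\pi\lambda_n,\pi\lambda_n)$. If $W\in C(\R;\mathcal S(\R^2))$ solves the free equation for large $|t|$, then $1_{D_n}\Pi_{\lambda_n}W\to W$ in $L^4(\R^3)$.
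\end{lemma}
\begin{proof}
On $\R^2$ we have $|e^{it\Delta}g(x,y)|\lesssim_g\jp t^{-1}\jp{x/\jp t}^{-2}\jp{y/\jp t}^{-2}$. Summing over the translates gives \eqref{kernel}. On $\{|t|\le R\}$ the convergence follows from the rapid decay of $W$. For large $R$, \eqref{kernel} and conservation of the $L^2$ norm give
\[
\int_{R\le|t|\le\tau_n}\|\Pi_{\lambda_n}W(t)\|_{L^4}^4\,dt\lesssim_W\int_R^{\tau_n}(t^{-2}+\lambda_n^{-2})\,dt\le R^{-1}+\tau_n\lambda_n^{-2}.
\]
Since $W\in L^4(\R^3)$, we conclude by letting $n\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Induction on the mass and the proof of global well-posedness}\label{Induction}
In this section we assume Theorem \ref{refined} and treat both signs together. Define
\[
\mathcal L(M_0)=\sup\big\{\|u\|_{L^4(J)}:\ u\text{ is a solution on }J\times\RT,\ |J|\le1,\ M(u)\le M_0\big\}
\]
and $M_*=\sup\{M_0:\mathcal L(M_0)<\infty\}$. By Lemma \ref{local}(2), $M_*>0$. We shall prove that $M_*\ge M_{\rm thr}$. By Lemma \ref{local}(1) and Lemma \ref{persist}, this gives Theorems \ref{thm1} and \ref{thm2}, apart from \eqref{growth} and the blow-up example. Suppose then that $M_*<M_{\rm thr}$.

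\subsection{Extraction of a bubble}
We have $\mathcal L(M_*+1/n)=\infty$ for every $n$. Subdividing time intervals, we find solutions $u_n$ on $[0,T_n]$ with
\[
T_n\to0,\qquad M(u_n)\le M_*+1/n,\qquad\|u_n\|_{L^4([0,T_n])}\to\infty.
\]
By Lemma \ref{local}(2), $\|e^{it\Delta}u_n(0)\|_{L^4([0,T_n])}>\eps_0$ for large $n$. Apply Theorem \ref{refined} to $u_n(0)/\sqrt{M_*+1}$ with a small fixed $\delta$. We obtain $c>0$, dyadic squares $q_n$ of side $\lambda_n\ge\delta^2T_n^{-1/2}$, and points $(t_n,z_n)$ with $|t_n|\le T_n^{1/2}$, such that
\[
|e^{it_n\Delta}P_{q_n}u_n(0)(z_n)|\ge c\lambda_n .
\]

For $\xi_0\in\R\times\Z$, the Galilean map $u\mapsto e^{-iz\cdot\xi_0-it|\xi_0|^2}u(t,z+2t\xi_0)$ preserves both \eqref{NLS} and the free equation. We use it to move $q_n$ to $[0,\lambda_n)^2$. We then translate the concentration point to the origin of space-time and rescale by $\lambda_n$. These operations preserve the mass and the $L^4$ norm. The new solutions, still called $u_n$, live on $J_n'\times\R\times\T_{\lambda_n}$, where
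\[
J_n'\subset J_n:=[-\tau_n,\tau_n],\qquad\tau_n:=2\lambda_n^2T_n^{1/2}\to\infty,\qquad\tau_n/\lambda_n^2\to0.
\]
Let $s_n$ be the left endpoint of $J_n'$ and let $f_n=e^{-is_n\Delta}u_n(s_n)$. Then
\begin{equation}\label{bubble}
\|u_n\|_{L^4(J_n')}\to\infty,\qquad|P_{[0,1)^2}f_n(0)|\ge c.
\end{equation}

We identify $\R\times\T_{\lambda_n}$ with the strip $Z_n=\R\times[-\pi\lambda_n,\pi\lambda_n)$, extend functions by zero outside $Z_n$ or $J_n\times Z_n$, and write $\Pi_n=\Pi_{\lambda_n}$. Along a subsequence, $s_n\to s_\infty\in[-\infty,\infty]$ and $f_n\rightharpoonup\phi$ in $L^2(\R^2)$.

We claim that $\phi\ne0$. Take $\hat g\in C_c^\infty((0,1)^2)$ with $0\le\hat g\le1$ and $\hat g=1$ on $[\kappa,1-\kappa]^2$. By Plancherel and Cauchy--Schwarz,
\[
|P_{[0,1)^2}f_n(0)-\jp{f_n,\Pi_ng}|\lesssim(\kappa+\lambda_n^{-1})^{1/2}\|f_n\|_{L^2}.
\]
Since $\Pi_ng\to g$ in $L^2(\R^2)$, a small $\kappa$ gives $|\jp{\phi,g}|\ge c/2$, which proves the claim.

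Write $f_n=1_{Z_n}\phi+r_n$. Then $r_n\rightharpoonup0$ and $\limsup\|r_n\|_{L^2}^2\le M_*-\|\phi\|_{L^2}^2<M_*$. Let $v_n$ be the solution on $\R\times\T_{\lambda_n}$ with $v_n(s_n)=e^{is_n\Delta}r_n$. By scaling and the definition of $M_*$, there is $A$ such that, for large $n$, $v_n$ exists on $J_n$ and
\begin{equation}\label{vn}
\|v_n\|_{S(J_n)}\le A.
\end{equation}

\subsection{The remainder near the bubble}
\begin{lemma}\label{vanish}
For every $p<4$ we have $v_n\to0$ in $L^p_{\rm loc}(\R^3)$.
\end{lemma}
\begin{proof}
Fix $L\ge1$. By \eqref{vn} and Bernstein's inequality, $P_{\le L}v_n$ and its spatial gradient are uniformly bounded. By the equation, $\partial_tP_{\le L}v_n$ is bounded in $L^{4/3}_{\rm loc}(\R;L^\infty)$. So $P_{\le L}v_n$ is equicontinuous on compact sets. Together with Lemma \ref{smoothing}, this shows that $(v_n)$ is precompact in $L^2_{\rm loc}(\R^3)$. By \eqref{vn}, it is precompact in $L^p_{\rm loc}$ for all $p<4$.

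Let $V\in L^4(\R^3)$ be the limit of a subsequence. Then $F(v_n)\to F(V)$ in $L^1_{\rm loc}$, and hence weakly in $L^{4/3}(\R^3)$. For $g\in C_c^\infty(\R^2)$ and fixed $t$, Duhamel's formula gives
\[
\jp{v_n(t),\Pi_ng}=\jp{r_n,\Pi_ne^{-it\Delta}g}-i\int_{s_n}^t\jp{F(v_n(t')),\Pi_ne^{i(t'-t)\Delta}g}\,dt'.
\]
The first term on the right tends to zero. By Lemma \ref{period}, the test function in the integral converges strongly in $L^4(\R^3)$. The left side converges to $\jp{V(t),g}$ in $L^2_{\rm loc}(dt)$. Therefore
\[
V(t)=-i\int_{s_\infty}^te^{i(t-t')\Delta}F(V(t'))\,dt'\qquad\text{on }\R^2.
\]
The Euclidean Strichartz estimate now gives $\|V\|_{L^4(J)}\lesssim\|V\|_{L^4(J)}^3$ for every interval $J$ with endpoint $s_\infty$. This norm is continuous in the other endpoint and tends to zero as that endpoint approaches $s_\infty$. Hence $V=0$.
\end{proof}

\subsection{The proof of the space-time bound}
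There is $U\in C(\R;L^2(\R^2))\cap L^4(\R^3)$ with
\[
U(t)=e^{it\Delta}\phi-i\int_{s_\infty}^te^{i(t-t')\Delta}F(U(t'))\,dt'.
\]
Indeed, a contraction argument solves this equation near $s_\infty$, whether or not $s_\infty$ is finite. The solution has mass $\|\phi\|_{L^2}^2\le M_*<M_{\rm thr}$, so Theorem \ref{Dodson} applies.

Given $0<\eps<1$, choose $g\in C_c^\infty(\R^2)$ and $G\in C_c^\infty(\R^3)$ with $\|g-\phi\|_{L^2}+\|G-F(U)\|_{L^{4/3}}\le\eps$. Put
\[
W(t)=e^{it\Delta}g-i\int_{s_\infty}^te^{i(t-t')\Delta}G(t')\,dt',\qquad\tilde u_n=\Pi_nW+v_n .
\]
Then $\|W-U\|_{L^4}\lesssim\eps$, and Lemma \ref{period} gives
\begin{equation}\label{WU}
\limsup_{n\to\infty}\|\Pi_nW-U\|_{L^4(J_n\times Z_n)}\lesssim\eps.
\end{equation}
In particular $\|\tilde u_n\|_{L^4(J_n)}\le A'$ for large $n$, with $A'$ independent of $\eps$. Since $e^{-is_n\Delta}W(s_n)\to g$ in $\mathcal S(\R^2)$, we also have $\limsup\|\tilde u_n(s_n)-u_n(s_n)\|_{L^2}\le\eps$.

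The error in the equation is
\[
e_n=(i\partial_t+\Delta)\tilde u_n-F(\tilde u_n)=\Pi_nG+F(v_n)-F(\Pi_nW+v_n).
\]
By \eqref{WU}, we may replace $\Pi_nW$ by $U$ and $\Pi_nG$ by $F(U)$ at a cost $O(\eps)$. Thus
\[
\limsup_{n\to\infty}\|e_n\|_{L^{4/3}(J_n)}\lesssim\eps+\limsup_{n\to\infty}\big\||U|^2|v_n|+|U||v_n|^2\big\|_{L^{4/3}(\R^3)},
\]
with a constant depending only on $A$ and $\|U\|_{L^4}$. The last term is zero. To see this, approximate $U$ in $L^4$ by bounded functions of compact support, and use \eqref{vn} and Lemma \ref{vanish} with $p=\frac83$.

For $\eps$ small and $n$ large, Lemma \ref{local}(3) yields $\|u_n\|_{L^4(J_n')}\le A'+1$. This contradicts \eqref{bubble}, so $M_*\ge M_{\rm thr}$. \qed

\subsection{Blow-up at the threshold}
We complete the proof of Theorem \ref{thm2} by localizing the pseudo-conformal solution, as Burq--G\'erard--Tzvetkov \cite{BGT} did on plane domains. For $\kappa>0$, the function
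\[
U(t,z)=\frac\kappa t\,e^{i|z|^2/(4t)-i\kappa^2/t}\,Q\Big(\frac{\kappa z}t\Big),\qquad t>0,
\]
solves the focusing equation on $\R^2$. On $J_j=[\frac\kappa{j+1},\frac\kappa j]$ it satisfies $\|U\|_{L^4(J_j)}^4=\kappa\|Q\|_{L^4}^4$. Take $\chi\in C_c^\infty(\{|z|<3\})$ equal to $1$ for $|z|\le2$, and regard $\chi U$ as a function on $\RT$. Since $|Q|+|\nabla Q|\lesssim e^{-|z|}$, the error $H=(i\partial_t+\Delta)(\chi U)-F(\chi U)$ obeys $\|H\|_{L^{4/3}(J_j)}\le C_\kappa e^{-3j/2}$. Consider the map
\[
v\mapsto-i\int_0^te^{i(t-t')\Delta}\big(F(\chi U+v)-F(\chi U)-H\big)\,dt'
\]
on the ball $\sup_{j\ge j_0}e^j\|v\|_{S(J_j)}\le1$. By \eqref{Str}, the $S(J_j)$ norm of the image is at most
\[
C\sum_{k\ge j}\big((\kappa^{1/2}+e^{-2k})e^{-k}+C_\kappa e^{-3k/2}\big).
\]
In the same way, the Lipschitz constant of the map is $O(\kappa^{1/2}+e^{-2j_0})$. Choosing $\kappa$ small and then $j_0$ large, we obtain a fixed point $v$. The solution $u=\chi U+v$ has mass $\lim_{t\to0}\|\chi U(t)\|_{L^2}^2=\|Q\|_{L^2}^2$, and its $L^4$ norm diverges at $t=0$. \qed

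\section{The modified energy and the proof of the growth bound}\label{Imethod}
In this section and the next, the equation is defocusing and constants may depend on $s$ and $A$.

\subsection{Construction of the modified energy}
For even $k$, let $\Sigma_k=\{\xi_1-\xi_2+\dots-\xi_k=0\}\subset(\R\times\Z)^k$, with the measure $d\xi_1\cdots d\xi_{k-1}$. Put
\[
\Omega_k=|\xi_1|^2-|\xi_2|^2+\dots-|\xi_k|^2,\qquad
\Lambda_k(\sigma)=(2\pi)^{2-2k}\int_{\Sigma_k}\sigma\,\hat u(\xi_1)\overline{\hat u(\xi_2)}\cdots\overline{\hat u(\xi_k)},
\]
so that $\Lambda_k(1)=\int|u|^k$. On $\Sigma_4$, let $\Psi=w(|\xi_1|)^2-w(|\xi_2|)^2+w(|\xi_3|)^2-w(|\xi_4|)^2$.

We divide frequency space into the blocks $\mathcal B_K=\{|\xi|\le K\}$ and $\mathcal B_L=\{L/2<|\xi|\le L\}$ for dyadic $L>K$. We call $L$ the size of $\mathcal B_L$, and $u_L$ denotes the sharp projection of $u$ to $\mathcal B_L$. Under \eqref{hyp},
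\begin{equation}\label{cL}
\|u_L\|_{L^2}\lesssim c_L:=K/w(L)\le1,\qquad\text{and}\qquad c_L\sim L^{-s}\ \text{ for }L\gtrsim N.
\end{equation}
For a point of $\Sigma_k$, we write $L_1\ge\dots\ge L_k$ for the sizes of the blocks containing its frequencies, \emph{in decreasing order}. Note that $L_1\sim L_2$. Define
\[
\sigma_4=\begin{cases}
1,&\max_j|\xi_j|\le N,\\
\Psi/\Omega_4,&\max_j|\xi_j|>N\text{ and }|\Omega_4|>c_{L_1}L_1L_3,\\
0,&\text{otherwise},
\end{cases}
\qquad\mathcal E(u)=\|\nabla Iu\|_{L^2}^2+\tfrac12\Lambda_4(\sigma_4).
\]
Let $\mathcal R$ be the third, resonant, region. In the first region $\Psi=\Omega_4$, so $\Psi-\Omega_4\sigma_4=\Psi1_{\mathcal R}$ everywhere.

For an $H^\infty$ solution, the equation gives $\frac d{dt}\|\nabla Iu\|_{L^2}^2=\frac i2\Lambda_4(\Psi)$ and $\frac d{dt}\Lambda_4(\sigma_4)=-i\Lambda_4(\Omega_4\sigma_4)-i\Lambda_6(\sigma_6)$. Here, with $\xi_{jkl}=\xi_j-\xi_k+\xi_l$,
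\[
\sigma_6=\sigma_4(\xi_{123},\xi_4,\xi_5,\xi_6)-\sigma_4(\xi_1,\xi_{234},\xi_5,\xi_6)+\sigma_4(\xi_1,\xi_2,\xi_{345},\xi_6)-\sigma_4(\xi_1,\xi_2,\xi_3,\xi_{456}).
\]
Consequently
\begin{equation}\label{dE}
\frac d{dt}\mathcal E(u)=\frac i2\Lambda_4(\Psi1_{\mathcal R})-\frac i2\Lambda_6(\sigma_6).
\end{equation}

\subsection{Symbol bounds and the fixed-time estimate}
\begin{lemma}\label{symbols}
We have
\[
|\sigma_4|\lesssim\frac{m(L_1)m(L_3)}{c_{L_3}},\qquad|\Psi|1_{\mathcal R}\lesssim w(L_3)^2,\qquad|\sigma_6|\lesssim\frac{m(L_5)m(L_6)}{c_{L_3}}\,1_{L_1>N/3}.
\]
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{Psi}
|\Psi|\lesssim m(L_1)^2|\Omega_4|+w(L_3)^2 .
\end{equation}
We always have $|\Psi|\lesssim w(L_1)^2$. This proves \eqref{Psi} if $L_3\sim L_1$. It also does so if $L_3\ll L_1$ and the two largest frequencies have indices of equal parity, because then $|\Omega_4|\sim L_1^2$. In the remaining case we may assume that the two largest frequencies are $\xi_1,\xi_2$. Since $0\le w'\le m$,
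\[
|w(|\xi_1|)^2-w(|\xi_2|)^2|\lesssim m(L_1)^2\big||\xi_1|^2-|\xi_2|^2\big|\lesssim m(L_1)^2(|\Omega_4|+L_3^2),
\]
and \eqref{Psi} follows.

The first two bounds follow from \eqref{Psi}, since $c_{L_1}L_1L_3=KL_3/m(L_1)$, $m(L_1)\le m(L_3)$ and $K\le w(L_3)$. If all six frequencies have length at most $N/3$, then $\sigma_6=1-1+1-1=0$. In general, let $L_1'\ge\dots\ge L_4'$ be the block sizes of the arguments of one term of $\sigma_6$. Three of these arguments are among $\xi_1,\dots,\xi_6$, so $L_1'\ge L_5$ and $L_3'\ge L_6$. At least two of them involve neither of the two largest $\xi_j$, so $L_3'\lesssim L_3$. The third bound now follows from the first.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-fixed}]
The difference $\mathcal E-E_N$ is the part of $\frac12\Lambda_4(\sigma_4)$ with $L_1>N$. Fix the four blocks, and put the Fourier transforms of the two highest factors in $L^2$ and the other two in $L^1$. By \eqref{cL} and Lemma \ref{symbols}, the contribution is at most a constant times
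\[
\frac{m(L_1)m(L_3)}{c_{L_3}}\,c_{L_1}^2\,(L_3c_{L_3})(L_4c_{L_4})=Kc_{L_1}^2w(L_3)\frac{m(L_1)}{m(L_4)}\le K^2c_{L_1}.
\]
The sum over all blocks is $\lesssim K^2\sum_{L_1>N}L_1^{-s}(\log L_1)^3\lesssim K^2N^{-s/2}$.
\end{proof}

\subsection{The proof of the growth bound}
We prove \eqref{growth}, assuming Proposition \ref{prop-incr}. By continuous dependence we may take $u_0\in H^\infty$. We have $\|\nabla Iu_0\|_{L^2}\lesssim K\|u_0\|_{H^s}$. With the inequality $\|f\|_{L^4}^4\lesssim\|f\|_{L^2}^2\|f\|_{H^1}^2$, this allows us to fix $A=A(s,\|u_0\|_{H^s})$ such that $\|u_0\|_{L^2}\le A$ and $E_N(u_0)\le\frac12A^2K^2$.

Note that $\sum_Lw(L)^2\|P_{>L}f\|_{L^2}^2\sim\|\nabla If\|_{L^2}^2$. Hence, if $u(t_0)$ satisfies \eqref{hyp}, then \eqref{L4} and Lemma \ref{persist} give
\begin{equation}\label{unit}
\sup_{t_0\le t\le t_0+1}\|\nabla Iu(t)\|_{L^2}\lesssim K,\qquad\|P_{>L}F(u)\|_{L^{4/3}([t_0,t_0+1])}\lesssim K/w(L).
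\end{equation}
Let $0<\eps<s$. Suppose that \eqref{hyp} holds at the times $0,1,\dots,j-1$, where $j\le N^{2s-2\eps}$. By \eqref{unit}, Proposition \ref{prop-fixed} also applies at time $j$. Therefore
\[
\|\nabla Iu(j)\|_{L^2}^2\le E_N(u(j))\le\tfrac12A^2K^2+CK^2\big(N^{-s/2}+jN^{-2s+\eps}\big)\le A^2K^2,
\]
provided that $N$ is large in terms of $A,s,\eps$. By induction and \eqref{unit}, $\|\nabla Iu(T)\|_{L^2}\lesssim K$ for $0\le T\le N^{2s-2\eps}$. Splitting at frequency $N$ and interpolating the low part with the mass, we get
\[
\|u(T)\|_{H^s}\lesssim\|u_0\|_{L^2}+\|u_0\|_{L^2}^{1-s}\|\nabla Iu(T)\|_{L^2}^s+N^{s-1}\|\nabla Iu(T)\|_{L^2}\lesssim N^{s(1-s)}.
\]
Take $N\sim T^{1/(2s-2\eps)}$. Since $\eps$ is arbitrary, \eqref{growth} follows. \qed

\section{The proof of the sextilinear and quadrilinear estimates}\label{Multi}
We prove Proposition \ref{prop-incr} with $t_0=0$ by estimating the two terms of \eqref{dE}. Throughout, $\eps>0$ is small compared with $s$.

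\subsection{Reduction to free waves}
Let $\|v\|_{X^{0,b}}=\|e^{-it\Delta}v\|_{H^b_tL^2_z}$ be the Bourgain norm, and let $G_L=1_{[0,1]}(t)F(u)_L$. By \eqref{L4} and \eqref{unit}, $G_L$ is the projection to $\mathcal B_L$ of a function whose $L^{4/3}([0,1])$ norm is $O(c_L)$. The dual of the embedding $X^{0,\frac12+\eps}\subset L^4([0,1])$ gives $\|G_L\|_{X^{0,-\frac12-\eps}}\lesssim c_L$. Sobolev's inequality in $t$ and Bernstein's inequality in $z$ give
\[
\|G_L\|_{X^{0,-\frac14}}\lesssim\|G_L\|_{L^{4/3}_tL^2_z}\lesssim L^{1/2}c_L .
\]
By interpolation, $\|G_L\|_{X^{0,-\frac12+\eps}}\lesssim L^{4\eps}c_L$. The standard linear estimate in Bourgain spaces shows that $u_L|_{[0,1]}$ has an extension whose $X^{0,\frac12+\eps}$ norm is $O(L^{4\eps}c_L)$. Fourier inversion in time then gives, for $0\le t\le1$,
\begin{equation}\label{super}
u_L(t)=\int e^{it\tau}e^{it\Delta}f_{L,\tau}\,d\tau,\qquad\operatorname{supp}\hat f_{L,\tau}\subset\mathcal B_L,\qquad\int\|f_{L,\tau}\|_{L^2}\,d\tau\lesssim L^{4\eps}c_L .
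\end{equation}

Fix $k\in\{4,6\}$ and one block for each of the $k$ frequencies. Let $\Lambda_k^{\rm bl}$ be the corresponding part of $\Lambda_k$, and set
\[
\|\sigma\|_*=\sup_{\tau,f_1,\dots,f_k}\int_{\Sigma_k}|\sigma|\,1_{|\Omega_k-\tau|\le1}\prod_{j=1}^kf_j(\xi_j).
\]
Here $\tau\in\R$, and $f_j\ge0$ is supported in the $j$th block with $\|f_j\|_{L^2}=1$. We have $|\int_0^1e^{it(\tau-\Omega_k)}dt|\lesssim\jp{\tau-\Omega_k}^{-1}$ and $|\Omega_k|\lesssim L_1^2$. So cutting the range of $\Omega_k$ into unit intervals costs a factor $\log L_1$, and \eqref{super} yields
\begin{equation}\label{transfer}
\Big|\int_0^1\Lambda_k^{\rm bl}(\sigma)\,dt\Big|\lesssim L_1^{25\eps}\|\sigma\|_*\prod_{j=1}^kc_{L_j}.
\end{equation}
We also have
\begin{equation}\label{basic}
\|1\|_*\lesssim1\quad(k=4),\qquad\|1\|_*\lesssim L_5L_6\quad(k=6).
\end{equation}
Indeed, majorize $1_{[-1,1]}$ by the Fourier transform of a Schwartz function $\vartheta$. The integral defining $\|1\|_*$ is then at most $C\iint|\vartheta(t)|\prod_j|e^{it\Delta}\check f_j|\,dz\,dt$. Apply \eqref{Str} on unit intervals to the four highest factors, and Bernstein's inequality in $L^\infty$ to the others.

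\subsection{The sextilinear estimate}
By Lemma \ref{symbols}, \eqref{transfer}, \eqref{basic} and the identity $m(L)Lc_L=K$,
\begin{equation}\label{six}
\Big|\int_0^1\Lambda_6^{\rm bl}(\sigma_6)\,dt\Big|\lesssim L_1^{25\eps}K^2c_{L_1}c_{L_2}c_{L_4}\lesssim L_1^{25\eps}K^2c_{L_1}^2 .
\end{equation}

\subsection{The quadrilinear estimate}
The next lemma plays the role of the angularly refined bilinear estimates of \cite{CKSTT08,Takaoka,CSYZZ}.

\begin{lemma}\label{rect}
If $k=4$ and $\theta\ge L_4/L_3$, then $\|1_{|\Omega_4|\le\theta L_1L_3}\|_*\lesssim\theta$.
\end{lemma}
\begin{proof}
By \eqref{basic} we may assume that $\theta\ll1$. The three highest blocks are then annuli. By symmetry, we may assume that $\xi_4$ lies in the lowest block and that the block of $\xi_3$ is not higher than that of $\xi_1$. Write
\[
a=\xi_3-\xi_4=(\alpha,n),\qquad b=\xi_1-\xi_4=(\beta,n'),\qquad\xi_2=\xi_4+a+b,\qquad\Omega_4=-2a\cdot b .
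\]
Then $|b|\sim|\xi_1|\sim L_1$ and $|a|\sim|\xi_3|\gtrsim L_3$. On the domain of integration $a$ and $b$ are thus almost orthogonal. Hence $|\xi_2|\sim L_1$, and so $|\xi_3|\sim L_3$. Moreover $|\xi_1\cdot\xi_3|\le|a\cdot b|+O(L_4L_1)\lesssim\theta L_1L_3$.

Cut $f_1$ and $f_3$ into angular sectors of aperture $\theta$. Each sector of one function interacts with $O(1)$ sectors of the other. By Cauchy--Schwarz it suffices to treat one pair of sectors. So we may assume that, for some unit vector $e$,
\[
|\xi_3\cdot e^\perp|\lesssim\theta L_3\ \text{ on }\operatorname{supp}f_3,\qquad|\xi_1\cdot e|\lesssim\theta L_1\ \text{ on }\operatorname{supp}f_1 .
\]

We use the following estimate. If $f_3$ is supported on $O(\theta L_3)$ rows, then for every $D>0$
\begin{equation}\label{rows}
\int_{\Sigma_4}1_{\max(|\alpha|,|\beta|)\ge D}\,1_{|\Omega_4-\tau|\le1}\prod_jf_j(\xi_j)\lesssim\frac{\theta L_3}D\prod_j\|f_j\|_{L^2}.
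\end{equation}
To prove it, fix the four rows and put $h_j=\|f_j(\cdot,\eta_j)\|_{L^2(\R)}$. For fixed $\alpha$ with $|\alpha|\ge D$, the condition on $\Omega_4=-2(\alpha\beta+nn')$ confines $\beta$ to an interval of length at most $1/D$. Apply Cauchy--Schwarz in $(\mu_4,\alpha,\beta)$ to the two products
\[
f_4(\mu_4)f_3(\mu_4+\alpha)\qquad\text{and}\qquad f_1(\mu_4+\beta)f_2(\mu_4+\beta+\alpha).
\]
This bounds the integral over $|\alpha|\ge D$ by $D^{-1}h_1h_2h_3h_4$. The region $|\beta|\ge D$ is symmetric. The sum of $h_1h_2h_3h_4$ over the rows is at most $\|h_1\|_{\ell^2}\|h_2\|_{\ell^2}\|h_3\|_{\ell^1}\|h_4\|_{\ell^1}$. As $f_4$ also lives on $O(\theta L_3)$ rows, \eqref{rows} follows.

Let $\gamma=|e\cdot(0,1)|$, and let $C_1$ be a large absolute constant. If $\gamma\le\frac12$, then $|\alpha|\sim L_3$. If $\gamma\le C_1\theta$, then in addition $f_3$ lives on $O(\theta L_3)$ rows, and \eqref{rows} with $D\sim L_3$ proves the lemma.

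Suppose that $\gamma>C_1\theta$. Since $|b\cdot e^\perp|\sim L_1$ and $|b\cdot e|\lesssim\theta L_1$, we have $|\beta|\gtrsim\gamma L_1$. Whether or not $\gamma\le\frac12$, we may therefore take $D\sim L_3+\gamma L_1$. Put $\ell=\theta L_3/\gamma$, and cut $f_3$ into the pieces on which $\xi_3\cdot e\in[j\ell,(j+1)\ell)$, $j\in\Z$. Each piece lives on $O(\theta L_3)$ rows. For the $j$th piece we may restrict $f_2$ to the slab $\xi_2\cdot e=j\ell+O(\ell+\theta L_1)$, and these slabs overlap $O(1+\gamma L_1/L_3)$ times. By \eqref{rows} and Cauchy--Schwarz in $j$, the integral is at most a constant times
\[
\frac{\theta L_3}{L_3+\gamma L_1}\Big(1+\frac{\gamma L_1}{L_3}\Big)^{1/2}\prod_j\|f_j\|_{L^2}\le\theta\prod_j\|f_j\|_{L^2}.\qedhere
\]
\end{proof}

Apply Lemma \ref{rect} with $\theta=c_{L_1}+L_4/L_3$. By Lemma \ref{symbols} and \eqref{transfer},
\begin{equation}\label{four}
\Big|\int_0^1\Lambda_4^{\rm bl}(\Psi1_{\mathcal R})\,dt\Big|\lesssim L_1^{25\eps}K^2c_{L_1}^2\Big(c_{L_1}+\frac{L_4}{L_3}\Big)\frac{c_{L_4}}{c_{L_3}}\lesssim L_1^{25\eps}K^2c_{L_1}^2 .
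\end{equation}
In the last step we used $c_{L_1}\le c_{L_3}$, $c_{L_4}\le1$ and $L_4c_{L_4}\le L_3c_{L_3}$.

Only blocks with $L_1>N/3$ occur in \eqref{six} and \eqref{four}. For each $L_1$ there are $O((\log L_1)^5)$ choices of blocks. By \eqref{dE} and \eqref{cL},
\[
|\mathcal E(u(1))-\mathcal E(u(0))|\lesssim K^2\sum_{L_1>N/3}L_1^{-2s+26\eps}\lesssim K^2N^{-2s+26\eps}.
\]
Renaming $\eps$, we obtain Proposition \ref{prop-incr}. \qed

\section{The proof of the refined Strichartz estimate}\label{Refined}
This section uses only the linear results of Section \ref{Pre}. By density we may assume that $\hat f$ is bounded and has compact support. Let $J=[-T^{1/2},T^{1/2}]$. For a dyadic square $q$ with $\ell(q)\ge1$, put
\[
u_q=e^{it\Delta}P_qf,\qquad r_q=\|P_qf\|_{L^2},\qquad a_q=\ell(q)^{-1}\|u_q\|_{L^\infty(J)}.
\]
The set $q\cap(\R\times\Z)$ has measure $\ell(q)^2$. Hence
\begin{equation}\label{aq}
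a_q\lesssim\ell(q)^{-1}\int_q|\hat f|\,d\xi\lesssim r_q .
\end{equation}

\subsection{Nearly vertical interactions}
\begin{lemma}\label{vertical}
Let $\Gamma=\{\zeta=(\alpha,n)\in\R\times\Z:|\alpha|\le6\delta\max(|\zeta|,T^{-1/2})\}$, and let $\mathcal V$ be any measurable set of pairs $(\xi,\xi')$ with $\xi-\xi'\in\Gamma$. Then
\[
\Big\|\iint_{\mathcal V}e^{iz\cdot(\xi+\xi')-it(|\xi|^2+|\xi'|^2)}\hat f(\xi)\hat f(\xi')\,d\xi\,d\xi'\Big\|_{L^2([0,T])}^2\lesssim(\delta+T^{1/2})\|f\|_{L^2}^4 .
\]
\end{lemma}
\begin{proof}
Multiply by $\psi(t/T)$, and apply Plancherel's theorem in $(t,z)$ and then Cauchy--Schwarz. Since $2|\xi|^2+2|\xi'|^2=|\xi+\xi'|^2+|\xi-\xi'|^2$, the left side is at most
\[
CT\sup_{R\ge0}\big|\{\zeta\in\Gamma:R\le|\zeta|^2\le R+T^{-1}\}\big|\;\|f\|_{L^2}^4 .
\]
Put $r=(R+T^{-1})^{1/2}\ge T^{-1/2}$. The measure above is at most $\sum_{n\in\Z}h(n)$, where
\[
h(y)=\big|\{\alpha\in\R:|\alpha|\le6\delta r,\ R\le\alpha^2+y^2\le r^2\}\big|,\qquad y\in\R.
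\]
Explicitly, $\frac12h(y)=\min(6\delta r,(r^2-y^2)_+^{1/2})-\min(6\delta r,(R-y^2)_+^{1/2})$. So $h\le2T^{-1/2}$, and $\R$ splits into $O(1)$ intervals on which $h$ is monotone. It follows that $\sum_nh(n)\lesssim\int h\,dy+T^{-1/2}$. For fixed $|\alpha|\le6\delta r\le r/2$, the set of admissible $y$ has length $O(1/(Tr))$. Thus $\int h\,dy\lesssim\delta/T$, which proves the lemma.
\end{proof}

\subsection{Transversal interactions}
\begin{proposition}\label{transversal}
Let $q,q'$ be dyadic squares of side $N\ge1$ at distance at most $6N/\delta$. Suppose that their projections to the $\mu$-axis are at distance at least $N$. Then
\[
\|u_qu_{q'}\|_{L^2(J)}^2\lesssim_\delta(r_q^2r_{q'}^2)^{\frac78}\big(r_qr_{q'}a_qa_{q'}+|J|\,r_q^2r_{q'}^2\big)^{\frac18}.
\]
\end{proposition}
\begin{proof}
Constants may depend on $\delta$. After a Galilean transformation we may assume that $q,q'\subset\{|\xi|\lesssim N\}$. Let $p=\frac74$. Divide $J\times\RT$ into the cells
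\[
B=B_{n,j}=\big(J\cap[\tfrac nN,\tfrac{n+1}N)\big)\times[j,j+1)\times\T,\qquad n,j\in\Z.
\]

\textbf{Step 1: one cell.} Let $\rho_j(t)=\int_{\RT}\jp{x-j}^{-2}|u_q(t)|^2dz$, and define $\rho_j'$ from $u_{q'}$ in the same way. We claim that
\begin{equation}\label{cell}
\|u_qu_{q'}\|_{L^p(B_{n,j})}^2\lesssim N^{4-8/p}\rho_j(t_0)\rho_j'(t_0)\qquad\text{for all }t_0\in[\tfrac nN,\tfrac{n+1}N].
\end{equation}
Translate $t_0$ to $0$, and view $u_q,u_{q'}$ as functions on $\R^2$ that are periodic in $y$. Take $\chi\in\mathcal S(\R^2)$ with $\hat\chi(0)=1$ and $\operatorname{supp}\hat\chi\subset\{|\xi|\le\frac14\}$. By Poisson summation, $\sum_{\nu\in\Z^2}\chi(z-\nu)=1$. Hence
\[
u_q(t)=\sum_{\nu\in\Z^2}e^{it\Delta_{\R^2}}g_\nu,\qquad g_\nu=\chi(\cdot-\nu)u_q(0),
\]
and likewise $u_{q'}(t)=\sum_{\nu'}e^{it\Delta_{\R^2}}g'_{\nu'}$. The Fourier supports of $g_\nu$ and $g'_{\nu'}$ are at distance at least $N/2$.

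Applying $(1-\Delta_\xi)^2$ to $e^{-it|\xi|^2}e^{i\nu\cdot\xi}\hat g_\nu(\xi)$ and using $|\xi|\lesssim N$, we find
\[
\jp{z-\nu}^4e^{it\Delta}g_\nu=\sum_{l=0}^4(Nt)^le^{it\Delta}g_{\nu,l},\qquad\|g_{\nu,l}\|_{L^2}\lesssim d_\nu:=\|\jp{z-\nu}^4g_\nu\|_{L^2(\R^2)}.
\]
Here $g_{\nu,l}$ does not depend on $t$, and its Fourier support lies in that of $g_\nu$. The same holds for $g'_{\nu'}$, with norms $d'_{\nu'}$. On the cell we have $N|t|\le1$ and $\jp{z-\nu}\sim\jp{z_j-\nu}$, where $z_j=(j,0)$. Theorem \ref{TaoThm} therefore gives
\[
\|u_qu_{q'}\|_{L^p(B_{n,j})}\lesssim N^{2-4/p}\Big(\sum_\nu\jp{z_j-\nu}^{-4}d_\nu\Big)\Big(\sum_{\nu'}\jp{z_j-\nu'}^{-4}d'_{\nu'}\Big).
\]
By Cauchy--Schwarz, the square of the first sum is $\lesssim\int_{\R^2}\jp{z-z_j}^{-4}|u_q(0)|^2dz\lesssim\rho_j(0)$. The second sum is treated in the same way, and \eqref{cell} follows.

\textbf{Step 2: summation over the cells.} Suppose that $g,g'\in L^2(\R)$ have Fourier supports in two intervals at distance at least $N$. Plancherel's theorem and the change of variables $(\mu,\mu')\mapsto(\mu+\mu',\mu^2+\mu'^2)$ give the classical bound
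\[
\iint_{\R^2}|e^{it\partial_x^2}g(x)|^2|e^{it\partial_x^2}g'(x+x_0)|^2\,dx\,dt\lesssim N^{-1}\|g\|_{L^2}^2\|g'\|_{L^2}^2,\qquad x_0\in\R.
\]
Apply it to each pair of Fourier modes in $y$ of $u_q$ and $u_{q'}$. Since $\sum_j\jp{x-j}^{-2}\jp{x'-j}^{-2}\lesssim\jp{x-x'}^{-2}$, we obtain $\int_\R\sum_j\rho_j\rho_j'\,dt\lesssim N^{-1}r_q^2r_{q'}^2$. Now average \eqref{cell} over $t_0$ and sum over the cells:
\begin{equation}\label{cells}
\sum_B\|u_qu_{q'}\|_{L^p(B)}^2\lesssim N^{4-8/p}r_q^2r_{q'}^2 .
\end{equation}

\textbf{Step 3: the maxima on the cells.} Let $a(B)=N^{-1}\|u_q\|_{L^\infty(B)}$. We claim that
\begin{equation}\label{sampling}
\Big(\sum_Ba(B)^4\Big)^{1/2}\lesssim r_qa_q+|J|\,r_q^2 .
\end{equation}
Choose finitely many cells and a point $(t_B,z_B)$ in each, and let $b_B=N^{-1}u_q(t_B,z_B)$. It suffices to bound $\|b\|_{\ell^4}^2$ by the right side of \eqref{sampling}.

Take a real $\varphi_1\in C_c^\infty(\R^2)$, depending only on $\delta$, such that $\varphi_1(\xi/N)=1$ on $q$. Then $b_B=\jp{P_qf,e_B}$, where $\hat e_B(\xi)=N^{-1}\varphi_1(\xi/N)e^{-iz_B\cdot\xi+it_B|\xi|^2}$. If $\hat g=\varphi_1^2$, then
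\[
\jp{e_{B'},e_B}=\big(e^{iN^2(t_B-t_{B'})\Delta}\Pi_Ng\big)\big(N(z_B-z_{B'})\big).
\]
Let $B=B_{n,j}$, $B'=B_{n',j'}$ and $d=|n-n'|$. If $d\le1$, then $N^2|t_B-t_{B'}|\le2N$. If $d\ge2$, then $N^2|t_B-t_{B'}|\sim Nd$ and $d\le2N|J|$. By \eqref{kernel},
\[
|\jp{e_{B'},e_B}|\lesssim1_{d\le1}\jp{j-j'}^{-2}+1_{2\le d\le2N|J|}\,N^{-1}\jp{(j-j')/d}^{-2}.
\]
As a function of $(n-n',j-j')$, the first term has $\ell^1$ norm $O(1)$. The second has $\ell^2$ norm $\lesssim N^{-1}(\sum_{d\le2N|J|}d)^{1/2}\lesssim|J|$. For any coefficients $c_B$, Young's inequality gives
\[
\Big\|\sum_Bc_Be_B\Big\|_{L^2}^2\lesssim\|c\|_{\ell^2}^2+|J|\,\|c\|_{\ell^{4/3}}^2 .
\]
Take $c_B=|b_B|^2b_B$. Since $|b_B|\le a_q$,
\[
\|b\|_{\ell^4}^4=\Big\langle P_qf,\sum_Bc_Be_B\Big\rangle\lesssim r_q\big(a_q\|b\|_{\ell^4}^2+|J|^{1/2}\|b\|_{\ell^4}^3\big).
\]
This implies \eqref{sampling}. The analogous bound holds for $a'(B)=N^{-1}\|u_{q'}\|_{L^\infty(B)}$.

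\textbf{Step 4: interpolation.} On each cell, $\|u_qu_{q'}\|_{L^2(B)}^2\le\|u_qu_{q'}\|_{L^p(B)}^p(N^2a(B)a'(B))^{2-p}$. We sum by H\"older's inequality and use \eqref{cells}. The powers of $N$ cancel, leaving
\[
\|u_qu_{q'}\|_{L^2(J)}^2\lesssim(r_q^2r_{q'}^2)^{\frac78}\Big(\sum_Ba(B)^2a'(B)^2\Big)^{\frac18}.
\]
Cauchy--Schwarz, \eqref{sampling} and \eqref{aq} finish the proof.
\end{proof}

\subsection{Summation over the scales}
We need the following variant of an inequality from \cite{MVV,BV}.

\begin{lemma}\label{cubes}
If $\|f\|_{L^2}\le1$, then $\sum_{\ell(q)\ge1}a_q^3\lesssim1$.
\end{lemma}
\begin{proof}
We use \eqref{aq}. For the squares of side $N$, split $g=|\hat f|$ into $g1_{g\le1/N}$ and $g1_{g>1/N}$. By H\"older's inequality, the first parts contribute at most
\[
\sum_NN\int_{g\le1/N}g^3\,d\xi\lesssim\int g^2\,d\xi\lesssim1.
\]
Since $\ell^1\subset\ell^3$, the second parts contribute at most
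\[
\Big(\sum_NN^{-1}\int_{g>1/N}g\,d\xi\Big)^3\lesssim\Big(\int g^2\,d\xi\Big)^3\lesssim1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{refined}]
The Whitney decomposition partitions $\{(\xi,\xi')\in\R^2\times\R^2:\xi\ne\xi'\}$ into products of two dyadic squares of equal size, whose closures are disjoint while the closures of their parents meet. Subdivide each square into $\delta^{-2}$ equal squares. We obtain a partition into products $q\times q'$ with
\[
\ell(q)=\ell(q')=N,\qquad N/\delta\le|\xi-\xi'|\le6N/\delta\quad\text{on }q\times q'.
\]
Each square occurs in $O_\delta(1)$ pairs. Since the products are disjoint,
\begin{equation}\label{disjoint}
\sum_{(q,q')}r_q^2r_{q'}^2\le1.
\end{equation}

Call a pair \emph{good} if $N\ge\delta^2T^{-1/2}$ and the projections of $q,q'$ to the $\mu$-axis are at distance at least $N$. Good pairs have $N\ge1$, because $T\le\delta^4$. On any other pair, either $|\xi-\xi'|\le6\delta T^{-1/2}$ or $|\mu-\mu'|\le2N\le2\delta|\xi-\xi'|$. In both cases $\xi-\xi'\in\Gamma$. Expanding $(e^{it\Delta}f)^2$ and applying Lemma \ref{vertical} to the union of these other pairs, we get
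\[
\|e^{it\Delta}f\|_{L^4([0,T])}^4\le C\delta+2\Big\|\sum_{\rm good}\psi(t/T)u_qu_{q'}\Big\|_{L^2(\R\times\RT)}^2 .
\]

The terms of the sum are almost orthogonal. Indeed, if $(\tau,\zeta)$ lies in the space-time Fourier support of $\psi(t/T)u_qu_{q'}$, then for some $\xi\in\bar q$ and $\xi'\in\bar q'$,
\[
\zeta=\xi+\xi',\qquad\big|2\tau+|\zeta|^2+|\xi-\xi'|^2\big|\le2/T .
\]
Since $|\xi-\xi'|\sim N/\delta$ and $N\ge\delta^2T^{-1/2}$, this leaves $O_\delta(1)$ possible values of $N$. For each of them, $q$ and $q'$ lie within $O(N/\delta)$ of $\zeta/2$. So the supports overlap $O_\delta(1)$ times.

Outside $J$ we have $|\psi(t/T)|^2\lesssim T\jp t^{-2}$. By \eqref{Str} on unit intervals and \eqref{disjoint}, it follows that
\[
\Big\|\sum_{\rm good}\psi(t/T)u_qu_{q'}\Big\|_{L^2}^2\lesssim_\delta\sum_{\rm good}\|\psi(t/T)u_qu_{q'}\|_{L^2}^2\lesssim T+\sum_{\rm good}\|u_qu_{q'}\|_{L^2(J)}^2 .
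\]
Proposition \ref{transversal}, H\"older's inequality and \eqref{disjoint} give
\[
\sum_{\rm good}\|u_qu_{q'}\|_{L^2(J)}^2\lesssim_\delta\Big(\sum_{\rm good}r_qr_{q'}a_qa_{q'}+T^{1/2}\Big)^{\frac18}\le\Big(\Big(\sum_{\rm good}a_q^2a_{q'}^2\Big)^{\frac12}+T^{1/2}\Big)^{\frac18}.
\]
Every square in a good pair has $a_q\le\mathcal A$. By Lemma \ref{cubes}, $\sum_{\rm good}a_q^2a_{q'}^2\lesssim_\delta\mathcal A\sum_qa_q^3\lesssim\mathcal A$. This proves Theorem \ref{refined}, and completes the proofs of Theorems \ref{thm1} and \ref{thm2}.
\end{proof}

\end{document}
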